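\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rm}{Rm}

\title[Sphere packings and spherical codes in dimensions 8 and 24]
{Sharp stability of sphere packings and the second term for spherical codes
in dimensions 8 and 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nearly optimal packings of equal balls in dimensions $8$ and $24$. We
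prove a sharp stability estimate: if the density at scale $s$ falls short of the
optimal one by a fraction $\omega$, then on a ball of radius $s$ the packing is
at mean distance $O(s\omega+1/s)$ from a single copy of the $E_8$ or Leech
lattice.

We deduce that the largest codes on $S^8$ and $S^{24}$ with small minimal angle
$\theta$ fall short of the Euclidean density by a fraction of exact order
$\theta^{2/3}$. The same holds on every closed manifold of these dimensions that
is not flat. The exponent results from the competition between a bulk misfit,
due to curvature, and the surface cost of the interfaces between grains.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A spherical code is a set of points on a sphere with a prescribed minimal
angular distance $\theta$. For small $\theta$ the largest codes have, to leading
order, the density of the best packing of Euclidean space. Curvature prevents
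them from reproducing that packing exactly.

Here we find the order of the resulting loss on $S^d$ for $d=8$ and $d=24$,
where the best Euclidean packings are given by the $E_8$ and Leech lattices
\cite{V,CKMRV}. To this end we determine how closely, and over what distance, a
nearly optimal packing of $\R^d$ has to follow the lattice.

Our starting point is an idea of Fanzon, Palombaro and Ponsiglione \cite{FPP}.
They consider two crystals with different lattice spacings. Matching them
without defects costs an energy proportional to the volume. Cutting the
interface into cells, and paying for defects along their boundaries, reduces the
cost to a surface term, so that defects are favoured beyond a critical size.
They then treat the amount of defects as a free parameter, and analyze the
optimum by rigidity and linearization.

We regard curvature as such a misfit. Rescale so that the points are at distance
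of order one and the sphere has radius $R\sim1/\theta$. A piece of lattice of
size $\ell$ fits on the sphere after a dilation of relative size $\ell^2/R^2$,
which wastes a volume $\ell^{d+2}/R^2$. Separating it from the neighbouring
pieces wastes a volume $\ell^{d-1}$. The two terms balance at the critical size
$\ell=R^{2/3}$, where the wasted fraction is $R^{-2/3}$. The difficulty is to
prove that nothing does better. In elastic crystals, for instance, an interface
between slightly rotated grains splits into dislocations and becomes cheap
\cite{LL,FGS}. One has to exclude every saving of this kind, for configurations
that come with no reference lattice and no deformation map.

Constructions of codes from pieces of a flat packing go back to Habicht and van
der Waerden \cite{HW}. In general dimension, the wrapped codes of Hamkins and
Zeger \cite{HZ} reach the Euclidean density up to $O(\theta^{1/2})$. Patching
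arguments also bound the error in related asymptotic formulas \cite{Bor}. These
results do not say that a loss must occur; for $S^8$ and $S^{24}$ we know of no
earlier result giving even the sign of the second term. As for stability, Gruber
\cite{Gr} proved that nearly optimal coverings of surfaces are locally almost
hexagonal. The work closest to ours is that of B\"or\"oczky, Radchenko and Ramos
\cite{BRR}. They show that a lattice packing in dimension $8$ or $24$ with
density deficit $\omega$ is $O(\omega^{1/2})$-close to the optimal lattice, and
that nearly optimal periodic packings resemble that lattice through suitable
large frames. We need an estimate for arbitrary packings that is linear in
$\omega$ and remains effective up to distances of order $1/\omega$.

The first part of the paper provides this estimate. We measure by $\delta_x(X,L)$
the distance near $x$ between a packing $X$ and a congruent copy $L$ of the
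lattice, and by $\omega_s(X)$ the density deficit at scale $s$. In Theorem
\ref{thm:stab} we prove that
\[
\min_L\fint_{B_s}\delta_x(X,L)\,dx\le C\,s\,\big(\omega_s(X)+C_0s^{-2}\big),
\]
and in Subsection \ref{ss:cons} we show that this is sharp. The proof has two
steps. In Proposition \ref{prop:lp} we bound the $L^1$ norm of the local defect
$\min_L\delta_x(X,L)$ by the deficit. This combines the functions of
\cite{V,CKMRV} and the uniqueness argument of Cohn and Elkies
\cite[Section 8]{CE} with the rigidity of the contact framework. The latter is
studied in \cite{BBC}; our proof is close in spirit to \cite{KP}.

The second step is Theorem \ref{thm:rig}, which passes from local lattices to a
single one. It takes the place of the rigidity estimate of \cite{FJM} used in
\cite{FPP}, and it allows arbitrary defects. We fit lattices locally, as in
\cite{Th,LM}, and encode them in a density wave that nearly solves the Helmholtz
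equation. Each amplitude of this wave is nearly constant along its own
direction, even across defects; similar amplitude equations are classical in
X-ray diffraction \cite{Ta}. We conclude by linearization and induction on
scales. The linear part is a relative of the Korn--Poincar\'e inequalities of
\cite{St,CCF}.

In the second part we turn to curved spaces. The construction outlined above is
carried out in Proposition \ref{prop:grains}. For the opposite bound we follow
the lattice orientation around a loop of critical size, and compare its rotation
with the holonomy. The outcome is Theorem \ref{thm:main}, valid on all closed
manifolds that are not flat. In particular, the maximal size $A(9,\theta)$ of a
code on $S^8$ satisfies
\[
c\,\theta^{2/3}\le 1-\frac{105\,\theta^8}{512\,\pi^4}\,A(9,\theta)\le
C\,\theta^{2/3}
\]
for all small $\theta$, and the analogous estimate holds on $S^{24}$.

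\section{Packings in flat space}

\subsection{Description of the setting}

Let $d\in\{8,24\}$ and let $\Lambda\subset\R^d$ be the $E_8$ or Leech lattice,
which is even and self-dual. Its shortest nonzero vectors have length
$r_0=\sqrt2$ or $r_0=2$, respectively. We denote their set by $\A$ and put
$m:=\#\A$. A \emph{packing} is a set whose points are at mutual distance at
least $r_0$. A \emph{crystal} is a set $L=p+Q\Lambda$ with $p\in\R^d$ and
$Q\in O(d)$; crystals form a compact family. We call $G\subset\A$
\emph{generating} if it generates the group $\Lambda$. We use the following
known facts.

\begin{itemize}
\item[(F1)] \cite{CS} The set $\A$ is generating, and every point of $\R^d$ is
at distance less than $2$ from $\Lambda$. Up to isometry, $\Lambda$ is the only
even unimodular lattice in $\R^d$ that is a packing.
\item[(F2)] \cite{DGS}, \cite[Chapter 14]{CS} The set $\A$ is a spherical
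$4$-design. For each $a\in\A$, the vectors $b\in\A$ with $a-b\in\A$ form a
$2$-design in the sphere $\{|x|=r_0,\ x\cdot a=r_0^2/2\}$, and therefore span
$\R^d$.
\item[(F3)] \cite{V,CKMRV} There is a radial Schwartz function $f$ with
$f(0)=\hat f(0)=1$, $\hat f\ge0$, and $f(x)\le0$ for $|x|\ge r_0$. Moreover,
$f(x)<0$ if $|x|\ge r_0$ and $|x|^2\notin2\Z$.
\end{itemize}

Let us record four consequences. First, by the design property,
\begin{equation}\label{design}
\sum_{a\in\A}a\otimes a=c_0I,\qquad |S|\le C\max_{a\in\A}|a\cdot Sa|\quad
\text{for symmetric }S,
\end{equation}
with $c_0>0$. Second,
\begin{equation}\label{gen}
\A\setminus H\ \text{ is generating for every hyperplane }H\ni0 .
\end{equation}
Indeed, if $a\in\A\cap H$, then (F2) gives $b\in\A\setminus H$ with $a-b\in\A$,
and $a=b+(a-b)$.

Third, consider the Poisson formula
$\sum_{\Lambda}f(tp)=t^{-d}\sum_\Lambda\hat f(p/t)$. At $t=1$ it shows that $f$
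and $\hat f$ vanish on $\Lambda\setminus\{0\}$. By the sign conditions, their
radial derivatives vanish there too, except possibly for $f'(r_0)$.
Differentiating at $t=1$ we get
\begin{equation}\label{simple}
m\,r_0\,f'(r_0)=-d\ne0 .
\end{equation}

Finally, let $G$ be generating and $Q\in O(d)$. If each $Qa$, $a\in G$, is close
enough to a point $b(a)\in\Lambda$, then
\begin{equation}\label{integ}
b(a)=Sa\quad\text{for all $a\in G$ and some }S\in\Aut(\Lambda).
\end{equation}
Indeed, the integers $b(a)\cdot b(a')$ and $a\cdot a'$ are close, hence equal.
So $b$ extends to an orthogonal map of $\Lambda$ into itself, which is onto
because it preserves volume.

For a closed set $X\subset\R^d$ put $h_X:=(\frac12-\dist(\cdot,X))_+$. We define
the local distance between two sets and the \emph{local defect} of $X$ by
\[
\delta_x(X,Y):=\sup_{B(x,10)}|h_X-h_Y|,\qquad
\e_X(x):=\min_{L\text{ crystal}}\delta_x(X,L).
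\]
Both are Lipschitz in $x$. If $\delta_x(X,Y)<\frac12$, every point of either set
in $B(x,10)$ is within $\delta_x(X,Y)$ of the other set. Fix a radial
$\f\in C_c^\infty(B_{20})$ with $0\le\f\le1$ and $\f=1$ on $B_{16}$, and put
$\f_s:=\f(\cdot/s)$. Since $\Lambda$ has one point per unit volume, we define
the \emph{deficit} of a packing at scale $s$ by
\[
\omega_s(X):=1-\frac{\sum_{p\in X}\f_s(p)^2}{\int\f_s^2\,dx}.
\]

To compare two crystals on a ball $B$ we use the metric
\[
\dist_B(L,L'):=\min\Big\{1,\ \inf_T\,\sup_{x\in B}|Tx-x|\Big\},
\]
where $T$ ranges over the isometries with $TL'=L$. Since $T$ is affine,
enlarging $B$ by a factor $\lambda$ increases $\dist_B$ by a factor at most
$C\lambda$. The \emph{wave} of $L=p+Q\Lambda$ is
\[
P_L(x):=\sum_{a\in\A}e^{2\pi i\,Qa\cdot(x-p)} .
\]
It depends only on $L$, takes values in $[-m,m]$, and solves
$\Delta P_L+4\pi^2r_0^2P_L=0$.

\medskip
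{\bf Notation.} We write $B(x,r)$ for open balls, $B_r:=B(0,r)$, and $\fint$ for
averages. In this section $c$ and $C$ are positive constants that may vary
between occurrences and depend only on $d$, unless a subscript shows a further
dependence. Sums over $a$ run over $\A$ unless otherwise stated.

\subsection{The deficit controls the local defect}

We begin with elementary comparisons.

\begin{lemma}\label{lem:comp}
Let $L,L'$ be crystals and let $X$ be closed.
\begin{itemize}
\item[i)] On any ball $B$ of radius at least $1$,
\[
\sup_B|h_L-h_{L'}|+\|P_L-P_{L'}\|_{C^2(B)}\le C\dist_B(L,L').
\]
\item[ii)] $\dist_{B(x,1)}(L,L')\le C\sup_{B(x,5)}|h_L-h_{L'}|$.
\item[iii)] $\min_L\sup_{B(x,r)}|h_X-h_L|\le C_r\int_{B(x,r+1)}\e_X$ for
$r\ge1$, with $C_r$ increasing in $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Property i) follows from $h_{L'}=h_L\circ T$ and $P_{L'}=P_L\circ T$.

For ii) we may assume that the supremum $t$ is small. Write $L=p+Q\Lambda$ with
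$|p-x|<2$. The points $p$ and $p+Qa$, $a\in\A$, are within $t$ of $L'$. Hence
$L'=p'+Q'\Lambda$ with $|p-p'|\le t$, and $|Q'b(a)-Qa|\le2t$ for suitable
$b(a)\in\Lambda$. By \eqref{integ}, $|Q'S-Q|\le Ct$ for some
$S\in\Aut(\Lambda)$, which gives ii).

For iii), tile $\R^d$ by closed cubes $K_j$ of diameter $1$. Let $y_j$ minimize
$\e_X$ on $K_j$, and let $L_j$ be a crystal attaining $\e_X(y_j)$. By ii),
\begin{equation}\label{neigh}
\dist_{B(y_i,1)}(L_i,L_j)\le C\int_{K_i\cup K_j}\e_X\qquad\text{if }
|y_i-y_j|\le5 .
\end{equation}
Summing along chains of adjacent cubes that meet $B(x,r)$, we see that the
corresponding crystals are at mutual distance at most
$C_r\int_{B(x,r+1)}\e_X$ on $B(x,r+1)$. By i), any one of them satisfies iii).
\end{proof}

The next lemma expresses the rigidity of the framework of contacts.

\begin{lemma}\label{lem:frame}
There is $n_0\ge15$ such that for every $u\colon\Lambda\cap B_{n_0}\to\R^d$
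there are a skew matrix $W$ and $t\in\R^d$ with
\[
\max_{p\in\Lambda\cap B_{15}}|u(p)-Wp-t|\le
C\max\big|a\cdot(u(p+a)-u(p))\big|,
\]
the last maximum being over $a\in\A$ and $p,p+a\in\Lambda\cap B_{n_0}$.
\end{lemma}

\begin{proof}
Put $\partial_au:=u(\cdot+a)-u$. Suppose first that $a\cdot\partial_au=0$ on all
of $\Lambda$ for every $a\in\A$. Then
$\partial_{a_1}\cdots\partial_{a_d}u=0$ for every basis $\{a_i\}\subset\A$ of
$\R^d$. View these products as elements of the group algebra
$\mathbb C[\Lambda]$, and let $\chi\colon\Lambda\to\mathbb C^*$ be a character
that annihilates all of them. The set $\{a\in\A:\chi(a)\ne1\}$ contains no
basis, so $\chi\equiv1$ by \eqref{gen}. By the Nullstellensatz, the ideal
generated by the products contains a power of the augmentation ideal. Thus all
differences of $u$ of some fixed order vanish, and $u$ is a polynomial.

Now $a\cdot u$ is a polynomial with period $a$, so $a\cdot(\nabla u)a=0$. By
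\eqref{design} the symmetric part of $\nabla u$ vanishes, and $u(p)=Wp+t$ with
$W$ skew.

Next, consider the restrictions to $B_r$ of the solutions of
$a\cdot\partial_au=0$ on $\Lambda\cap B_n$. These finite dimensional spaces
decrease with $n$, hence stabilize to a space $V_r$. The restriction
$V_{r+1}\to V_r$ is onto, so every element of $V_{15}$ extends to a solution on
$\Lambda$. Therefore, for large $n_0$, the left hand side of the claimed
inequality can be made zero whenever the right hand side vanishes. The
inequality follows by linear algebra.
\end{proof}

Fix an everywhere positive Schwartz function $\psi$ with $\int\psi=1$, such that
$\hat\psi$ is supported in a ball contained in $B_1\cap\{\hat f\ge\frac12\}$.
One can take a multiple of $|\psi_1|^2*|\psi_1|^2$, with $\hat\psi_1$ smooth and
of small support. For a packing $X$ let $\mu_X$ be its counting measure, and put
\[
Z_T(x):=\sum_{p\ne p'\in X\cap B(x,T)}|f(p-p')|+\int_{B(x,T)}(\psi*\mu_X-1)^2 .
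\]

\begin{lemma}\label{lem:cpt}
For all $r,\sigma>0$ there are $T\ge r+1$ and $\zeta>0$ such that
$Z_T(x)\le\zeta$ implies $\sup_{B(x,r)}|h_X-h_L|\le\sigma$ for some crystal $L$.
\end{lemma}

\begin{proof}
Otherwise we find packings $X_j$ that violate the conclusion at $x=0$ and
satisfy $Z_j(0)\to0$. A subsequence converges locally to a packing $X$ with
$\psi*\mu_X\equiv1$, all of whose squared distances are even integers by (F3).
It suffices to show that $X$ is a crystal.

The set $X$ has density one, and after a translation $0\in X$. Inner products of
points of $X$ are integers, so $X$ generates an even lattice $\Gamma$ of full
rank. The squared covolume of $\Gamma$ is a positive integer, and it is at most
one because $X\subset\Gamma$. Thus $\Gamma$ is unimodular, and
$\psi*\mu_\Gamma\equiv1$ by the Poisson formula. Since $\psi>0$, we get
$X=\Gamma$, and (F1) applies.
\end{proof}

\begin{proposition}\label{prop:lp}
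There is $C_0$ such that, for every packing $X$ and every $s\ge1$,
\[
\fint_{B_{16s}}\e_X\le C\big(\omega_s(X)+C_0s^{-2}\big).
\]
\end{proposition}

\begin{proof}
We first prove a pointwise bound. Let $\sigma$ be small, and take $T$ and
$\zeta$ from Lemma \ref{lem:cpt} with $r=n_0+2$. We claim that
\begin{equation}\label{point}
\e_X(x)\le C_\sigma Z_T(x)+C\sigma\int_{B(x,n_0+3)}\e_X .
\end{equation}
This is clear if $Z_T(x)>\zeta$. Otherwise
$\tau:=\min_L\sup_{B(x,n_0+2)}|h_X-h_L|\le\sigma$. After an isometry, the
optimal crystal is $\Lambda$ and $|x|<2$. Each $p\in\Lambda\cap B_{n_0}$ is
within $\tau$ of a unique point $p+u(p)\in X$, and these points include all of
$X\cap B(x,11)$. By \eqref{simple},
\[
|a\cdot\partial_au(p)|\le C\big(|a+\partial_au(p)|-r_0\big)+C\tau^2\le
CZ_T(x)+C\tau^2 .
\]
Lemma \ref{lem:frame} gives $W$ and $t$, of size $O(\tau)$. Comparison with the
crystal $t+e^W\Lambda$ yields $\e_X(x)\le CZ_T(x)+C\tau^2$. Since
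$\tau^2\le\sigma\tau$, Lemma \ref{lem:comp} iii) gives \eqref{point}.

Next we localize the linear programming bound. Let $\nu:=\f_s(\mu_X-dx)$. Since
$f$ is even and $\int f=1$, we have $|f*\f_s-\f_s|\le Cs^{-2}$. Expanding
$\iint f(x-y)\,d\nu\,d\nu$ and using (F3), we find
\begin{equation}\label{lp}
\sum_{p\ne p'\in X}\f_s(p)\f_s(p')|f(p-p')|+\int\hat f\,|\hat\nu|^2
=\omega_s(X)\int\f_s^2+O(s^{d-2}).
\end{equation}
By the choice of $\psi$,
\[
\int|\psi*\nu|^2\le2\int\hat f\,|\hat\nu|^2,\qquad
|\psi*\nu-\f_s\,(\psi*\mu_X-1)|\le C/s .
\]
Moreover, $\f_s(x)^2\le4\f_s(y)\f_s(y')+C_Ts^{-2}$ for $y,y'\in B(x,T)$. Hence
$\int\f_s^2Z_T$ is at most $C_T$ times the left hand side of \eqref{lp}, plus
$C_Ts^{d-2}$. In the same way,
\[
\int\f_s(x)^2\int_{B(x,n_0+3)}\e_X\,dy\,dx\le C\int\f_s^2\e_X+Cs^{d-2}.
\]
We multiply \eqref{point} by $\f_s^2$ and integrate. For a small fixed $\sigma$
the last term is absorbed, and the statement follows from \eqref{lp}.
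\end{proof}

\subsection{Density wave construction}

Until the end of the proof of Theorem \ref{thm:rig}, $X$ is an arbitrary closed
set and $\e:=\e_X$.

\begin{lemma}\label{lem:wave}
There is a smooth function $\rho\colon\R^d\to[-m,m]$ such that
\begin{itemize}
\item[i)] $|\Delta\rho+4\pi^2r_0^2\rho|(x)\le C\int_{B(x,3)}\e$ for all $x$;
\item[ii)] for all $x_0$ and $r\ge1$ there is a crystal $L$ with
\[
\delta_x(X,L)+|\rho(x)-P_L(x)|\le C_r\int_{B(x_0,r+11)}\e\qquad\text{for }
x\in B(x_0,r),
\]
where $C_r$ is increasing in $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K_j$, $y_j$, $L_j$ be as in the proof of Lemma \ref{lem:comp}. Take a
partition of unity $\zeta_j\ge0$, supported in $B(y_j,2)$ and with uniformly
bounded derivatives, and set $\rho:=\sum_j\zeta_jP_{L_j}$.

If $x\in B(y_i,2)$, then $\rho-P_{L_i}=\sum_j\zeta_j(P_{L_j}-P_{L_i})$. By
\eqref{neigh} and Lemma \ref{lem:comp} i), this function and its first two
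derivatives are bounded at $x$ by $C\int_{B(x,3)}\e$. This proves i).

By Lemma \ref{lem:comp} i) and ii), every crystal $L$ satisfies
$|P_{L_j}-P_L|(x)\le C(\e(y_j)+\delta_x(X,L))$ when $\zeta_j(x)\ne0$. Thus ii)
follows from Lemma \ref{lem:comp} iii), applied with radius $r+10$.
\end{proof}

For a ball $B$ we set
\[
E(B):=\min_L\fint_B|\rho-P_L|\le2m .
\]
We now compare $\rho$ with the wave $P$ of a reference crystal. After an
isometry we take this crystal to be $\Lambda$, so that $P=\sum_a\chi_a$ with
$\chi_a(x):=e^{2\pi ia\cdot x}$. Fix a radial mollifier
$\eta\in C_c^\infty(B_1)$, $\eta\ge0$. For $w\ge5$ let
$\eta_w:=w^{-d}\eta(\cdot/w)$, and define the amplitudes and the displacement by
\[
v_a:=\eta_w*\big((\rho-P)\overline{\chi_a}\big),\qquad
u:=-\frac1{2\pi c_0}\sum_aa\operatorname{Im}v_a .
\]
We also need the local averages
\begin{align*}
g_a(y)&:=\fint_{B(y,w)}|v_a|, & D(y)&:=\fint_{B(y,2w)}|\rho-P|,\\
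\e_w(y)&:=\fint_{B(y,3w)}\e, & E_w(y)&:=E(B(y,2w)).
\end{align*}
Since $P$ solves the Helmholtz equation and $|a|=r_0$,
\[
4\pi i\,a\cdot\nabla v_a=\eta_w*\big((\Delta\rho+4\pi^2r_0^2\rho)
\overline{\chi_a}\big)-(\Delta\eta_w)*\big((\rho-P)\overline{\chi_a}\big).
\]
Lemma \ref{lem:wave} i) then gives the transport estimate
\begin{equation}\label{transp}
|a\cdot\nabla g_a(y)|\le\fint_{B(y,w)}|a\cdot\nabla v_a|\le
C\big(\e_w(y)+w^{-2}D(y)\big).
\end{equation}
No smallness is required here. The next lemma says that the amplitudes of any
generating set determine the lattice.

\begin{lemma}\label{lem:amp}
There is $w_0\ge5$ such that the following holds for $w\ge w_0$.
\begin{itemize}
\item[i)] We have $g_a\le CD$ for all $a$, and
$D\le C\big(E_w+\sum_{a\in G}g_a\big)$ for every generating set $G$.
\item[ii)] For every $y$,
\[
\fint_{B(y,w)}\Big(\Big|\rho-P-\sum_av_a\chi_a\Big|+\sum_a|v_a+2\pi i\,a\cdot u|
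\Big)\le C\Big(E_w+D^2+\frac Dw\Big)(y).
\]
\item[iii)] For all crystals $L,L'$ and all balls $B$ of radius at least $2w_0$,
\[
\dist_B(L,L')\le C\fint_B|P_L-P_{L'}|\le C\fint_B\delta_x(L,L')\,dx .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $L'$ be a crystal and $\tau:=\dist_{B(y,2w)}(\Lambda,L')$. Define $v_a'$ and
$g_a'$ as above, with $P_{L'}$ in place of $\rho$.

Suppose that $\tau<1$, let $T$ attain $\tau$, and put $U(x):=x-Tx$. Then
$P_{L'}-P=\sum_b\chi_b(e^{-2\pi ib\cdot U}-1)$, and on $B(y,2w)$ we have
$|U|\le\tau$ and $|\nabla U|\le C\tau/w$. In $v_a'$, the terms with $b\ne a$ are
$O(\tau/w)$ after one integration by parts. Since $\eta_w$ reproduces affine
functions, on $B(y,w)$ we obtain
\begin{equation}\label{expan}
\begin{aligned}
v_a'&=-2\pi i\,a\cdot U+O(\tau^2+\tau/w),\\
P_{L'}-P&=-2\pi i\sum_a(a\cdot U)\chi_a+O(\tau^2).
\end{aligned}
\end{equation}

We claim that, for large $w$ and any $L'$,
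\begin{equation}\label{claim}
\tau\le C\sum_{a\in G}g_a'(y).
\end{equation}
Since $U$ is affine and $G$ spans $\R^d$, this follows from \eqref{expan} when
$\tau$ is small. So it suffices to show that $\tau=o(1)$ if the sum in
\eqref{claim} is $o(1)$ and $w\to\infty$. Write $L'=p+Q\Lambda$. Then
\[
v_a'(x)=\sum_{b\in\A}\hat\eta\big(w(Qb-a)\big)\,
e^{2\pi i(Qb\cdot(x-p)-a\cdot x)}-1+O(1/w).
\]
At most one $b=b(a)$ satisfies $|Qb-a|<r_0/2$, and the other terms are $O(1/w)$.
For $a\in G$, choose $x_a\in B(y,w)$ with $v_a'(x_a)=o(1)$. As $|\hat\eta|<1$
away from the origin and $\hat\eta\to0$ at infinity, $b(a)$ exists and
$w|Qb(a)-a|=o(1)$. By \eqref{integ} we may replace $Q$ by $QS$, and assume that
$b(a)=a$ and $w|Q-I|=o(1)$.

Let $Tx:=Q^{-1}(x-p)$. Then $Tx-x$ varies by $o(1)$ on $B(y,2w)$, and
$e^{2\pi ia\cdot(Tx_a-x_a)}=1+o(1)$ for $a\in G$. Since $G$ generates the
self-dual lattice $\Lambda$, the vector $Ty-y$ is within $o(1)$ of $\Lambda$.
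Composing $T$ with a lattice translation we get $\tau=o(1)$, and \eqref{claim}
is proved.

The bound $g_a\le CD$ is immediate, and likewise
$g'_a(y)\le C\fint_{B(y,2w)}|P_{L'}-P|$. Thus \eqref{claim} gives the first
inequality in iii); the second follows from Lemma \ref{lem:comp}.

Now let $L'$ attain $E_w(y)$. Then $|v_a-v_a'|\le CE_w(y)$ on $B(y,w)$, and
$D(y)\le E_w(y)+C\tau$. So i) follows from \eqref{claim}. By iii) we also have
$\tau\le C(D+E_w)(y)$. If $\tau=1$, then ii) is trivial, since its left hand
side is bounded. If $\tau<1$, then \eqref{expan} and \eqref{design} give
$u=U+O(E_w(y)+\tau^2+\tau/w)$ on $B(y,w)$, and ii) follows from \eqref{expan}.
\end{proof}

\subsection{Linearization and the rigidity estimate}

We start with the linear inequality.

\begin{lemma}\label{lem:lin}
Let $u\in L^1(B_{7/4};\R^d)$. Assume that for each $a\in\A$ there is
$b_a\in W^{1,1}(B_{7/4})$ with
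$\|a\cdot u-b_a\|_{L^1}+\|a\cdot\nabla b_a\|_{L^1}\le\beta$. Then
$\|u-Wx-t\|_{L^1(B_1)}\le C\beta$ for some skew $W$ and some $t\in\R^d$.
\end{lemma}

\begin{proof}
Let $J_au(x):=\int u(x-\tau a)j(\tau)\,d\tau$, where $j$ is a smooth probability
density supported in $|\tau|\le1/(8m)$. These operators commute, and
$\|(I-J_a)(a\cdot u)\|_{L^1(B_{3/2})}\le C\beta$. Write
\[
u=\sum_{S\subset\A}\ \prod_{a\in S}J_a\prod_{a\notin S}(I-J_a)\,u\qquad
\text{in }B_1 .
\]
If $\A\setminus S$ spans $\R^d$, the corresponding term is $O(\beta)$ in
$L^1(B_1)$, because so is its scalar product with each $a\notin S$. Otherwise
$S$ spans $\R^d$ by \eqref{gen}, and the term is the convolution of $u$ with a
smooth kernel. Hence $\|u-\Phi*u\|_{L^1(B_1)}\le C\beta$ for a fixed smooth
$\Phi$ supported in $\overline B_{1/4}$. Furthermore,
\[
a\cdot\nabla(\Phi*u)\,a=(a\cdot\nabla\Phi)*(a\cdot u-b_a)+\Phi*(a\cdot\nabla b_a)
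\]
is $O(\beta)$ in $C^1(B_1)$. By \eqref{design}, the same holds for the symmetric
gradient of $\Phi*u$. The second derivatives of a vector field are linear
combinations of the first derivatives of its symmetric gradient. Taylor's
formula at the origin completes the proof.
\end{proof}

In the next two lemmas we fix $x_0$, $s$ and $w$ with
\begin{equation}\label{scales}
w\ge w_0,\qquad 4\cdot8^d\,w\le s\le c_1w^2,
\end{equation}
where $c_1\in(0,1)$ is a small constant, and we set
\[
s':=8^{-d}s,\qquad\gamma:=\fint_{B(x_0,5s)}(E_w+s\,\e_w),\qquad
\overline D:=\fint_{B(x_0,3s)}D .
\]
The first one propagates closeness to $P$ from a small ball to a large one.

\begin{lemma}\label{lem:grow}
For every $x'\in B(x_0,s)$ we have
$\overline D\le C\fint_{B(x',s')}|\rho-P|+C\gamma$.
\end{lemma}

\begin{proof}
By \eqref{gen} and compactness, there is $c'\in(0,1)$ such that
$\{a\in\A:|a\cdot n|\ge c'|a|\}$ is generating for every unit vector $n$. Choose
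$c>0$ with $(1+c)\sqrt{1-c'^2}\le1-c$. Let $B:=B(x',r)$ and $B':=B(x',r')$, with
$r<r'\le\min\{(1+c)r,4s\}$.

For $y\in B'$, let $G(y)$ be the set of $a\in\A$ such that the line $y+\R a$
passes within $(1-c)r$ of $x'$. This set is generating. For $a\in G(y)$ the line
meets $B$ in a chord of length at least $cr$, so that by \eqref{transp} and
Lemma \ref{lem:amp} i)
\[
g_a(y)\le\frac Cr\int_{(y+\R a)\cap B}D+C\int_{(y+\R a)\cap B'}(\e_w+w^{-2}D).
\]
We insert this in the bound $D(y)\le C(E_w(y)+\sum_{G(y)}g_a(y))$ and integrate
over $B'$. By Fubini's theorem,
\[
\int_{B'}D\le C\int_BD+Cs^d\gamma+C\frac s{w^2}\int_{B'}D .
\]
For small $c_1$ the last term is absorbed. A bounded number of such steps leads
from $B(x',s'/2)$ to $B(x',4s)\supset B(x_0,3s)$. Finally,
$\int_{B(x',s'/2)}D\le\int_{B(x',s')}|\rho-P|$, because $2w\le s'/2$.
\end{proof}

The second lemma improves the approximation by changing the crystal.

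\begin{lemma}\label{lem:impr}
With $q:=d/(d-1)$ we have
\[
E(B(x_0,s))\le C\beta,\qquad\text{where }
\beta:=\gamma+\overline D^{\,q}+\frac s{w^2}\,\overline D .
\]
\end{lemma}

\begin{proof}
We may assume that $\beta\le1$. We first estimate the quadratic term in Lemma
\ref{lem:amp} ii). Set
\[
F_a(y):=\frac1s\int_{(y+\R a)\cap B(x_0,3s)}(D+s\,\e_w),\qquad
F:=\max_{\{a_i\}}\ \min_{1\le i\le d}F_{a_i},
\]
where $\{a_i\}$ ranges over the bases of $\R^d$ contained in $\A$. By
\eqref{transp}, $g_a\le CF_a$ on $B(x_0,2s)$. For each $y$, the set
$\{a:F_a(y)>F(y)\}$ contains no basis. Its complement in $\A$ is therefore
generating, and Lemma \ref{lem:amp} i) gives $D\le C(E_w+F)$ on $B(x_0,2s)$.

The function $F_a$ is constant in the direction $a$, and its integral over
$a^\perp$ is at most $Cs^{d-1}(\overline D+\gamma)$. The Loomis--Whitney
inequality \cite{LW}, after a linear change of variables, yields
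\[
\int F^q\le\sum_{\{a_i\}}\int\prod_{i=1}^dF_{a_i}^{1/(d-1)}\le
Cs^d(\overline D+\gamma)^q .
\]
Since $D$ and $E_w$ are bounded and $1<q\le2$, we have $D^2\le C(E_w+F^q)$ on
$B(x_0,2s)$. Thus $\fint_{B(x_0,2s)}D^2\le C\beta$.

Integrating Lemma \ref{lem:amp} ii) and \eqref{transp} over $y\in B(x_0,2s)$, we
now obtain
\begin{multline}\label{linz}
\fint_{B(x_0,7s/4)}\Big(\Big|\rho-P-\sum_av_a\chi_a\Big|
+\sum_a|v_a+2\pi i\,a\cdot u|\\
+s\sum_a|a\cdot\nabla v_a|\Big)\le C\beta .
\end{multline}
We rescale and apply Lemma \ref{lem:lin} with
$b_a=-\operatorname{Im}v_a/2\pi$. It provides $U(x)=W(x-x_0)+t$, with $W$ skew,
such that $\fint_{B(x_0,s)}|u-U|\le C\beta$. As
$\fint_{B(x_0,s)}|u|\le C\overline D$, we have
$s|W|+|t|\le C(\beta+\overline D)$.

Consider the isometry $Tx:=x_0-t+e^{-W}(x-x_0)$. The function $P\circ T$ is the
wave of a crystal, and on $B(x_0,s)$
\[
P\circ T=P-2\pi i\sum_a(a\cdot U)\chi_a+O(\beta^2+\overline D^{\,2}).
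\]
Together with \eqref{linz}, this gives
$\fint_{B(x_0,s)}|\rho-P\circ T|\le C\beta$.
\end{proof}

\begin{theorem}[Rigidity]\label{thm:rig}
For every closed set $X\subset\R^d$ and every $s\ge1$,
\[
\min_L\fint_{B_s}\delta_x(X,L)\,dx\le C\,s\fint_{B_{16s}}\e_X .
\]
\end{theorem}

\begin{proof}
We choose constants $\sigma$, $K$, $s_0$, $\kappa$ in this order, with
$\sigma<1$. In the induction below, $C$ does not depend on them. Set
$t(x,s):=\kappa^{-1}s\fint_{B(x,8s)}\e$. We prove that, for all $x$ and all
$s\ge2$,
\begin{equation}\label{ind}
t(x,s)\le1\quad\Longrightarrow\quad E(B(x,s))\le\sigma\,t(x,s).
\end{equation}
Since $E\le2m$, this implies the unconditional bound
\begin{equation}\label{ind2}
E(B(x,s))\le2m\,t(x,s).
\end{equation}

Take $K:=\max\{\sigma^{-2},4\cdot8^d\}$. Let $s_0$ be so large that, for
$s>s_0$ and $w:=s/K$, condition \eqref{scales} holds and $s/w^2\le\sigma$. For
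$2\le s\le s_0$, Lemma \ref{lem:wave} ii) gives
$E(B(x,s))\le C_{s_0}\kappa\,t(x,s)$. We choose $\kappa\le\sigma^2$ with
$C_{s_0}\kappa\le\sigma$, so that \eqref{ind} holds in this range.

Now let $s>s_0$, assume \eqref{ind} for all radii in $[2,s/2]$, and let
$t:=t(x_0,s)\le1$. Applying \eqref{ind2} at the radius $2w$ and using Fubini's
theorem, we get
\[
\gamma\le C(K^{-1}+\kappa)\,t\le C\sigma^2t .
\]
The average of $\fint_{B(x',8s')}\e$ over $x'\in B(x_0,s)$ is at most
$8^d\fint_{B(x_0,8s)}\e$. Hence there is $x'\in B(x_0,s)$ with $t(x',s')\le t$,
and by the induction hypothesis $E(B(x',s'))\le\sigma t$. We take as reference
the crystal that attains $E(B(x',s'))$. Lemma \ref{lem:grow} gives
$\overline D\le C\sigma t$, and Lemma \ref{lem:impr} gives
\[
E(B(x_0,s))\le C(\sigma^2+\sigma^q)\,t .
\]
This is at most $\sigma t$ if $\sigma$ was chosen small, and \eqref{ind} is
proved. From now on the four constants are fixed.

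It remains to return from $\rho$ to $X$. Given $x$, let $L'$ be the crystal of
Lemma \ref{lem:wave} ii) for the ball $B(x,2w_0)$. By Lemma \ref{lem:comp} i)
and Lemma \ref{lem:amp} iii), every crystal $L$ satisfies
\begin{align*}
\delta_x(X,L)&\le\delta_x(X,L')+C\fint_{B(x,2w_0)}|P_{L'}-P_L|\\
&\le C\fint_{B(x,2w_0)}|\rho-P_L|+C\int_{B(x,2w_0+11)}\e .
\end{align*}
If $s\ge2w_0+11$, we let $L$ attain $E(B_{2s})$, average over $x\in B_s$, and
use \eqref{ind2}. For smaller $s$ the statement follows from Lemma
\ref{lem:wave} ii).
\end{proof}

Proposition \ref{prop:lp} and Theorem \ref{thm:rig} together give the stability
estimate.

\begin{theorem}[Stability]\label{thm:stab}
Let $d\in\{8,24\}$. For every packing $X\subset\R^d$ and every $s\ge1$,
\[
\min_L\fint_{B_s}\delta_x(X,L)\,dx\le C\,s\,\big(\omega_s(X)+C_0s^{-2}\big).
\]
\end{theorem}

\subsection{Some considerations on the estimate}\label{ss:cons}

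Neither the linear dependence on $\omega_s$ nor the factor $s$ can be improved.
For large $s$ and $1/s\le t\le1/2$, open a gap of width $t$ in the lattice:
\[
X:=\big(\Lambda\cap\{x_1\le0\}\big)\cup\big((\Lambda\cap\{x_1>0\})+te_1\big).
\]
This is a packing, and $\omega_s(X)\le Ct/s$ by the Poisson formula. On the
other hand, let $L$ be any crystal. Lemma \ref{lem:amp} iii), applied on the two
balls $B(\pm\frac s2e_1,\frac s4)$, gives
\[
t\le C\dist_{B_s}(\Lambda,\Lambda+te_1)\le C\fint_{B_s}\delta_x(X,L)\,dx .
\]
So both sides in Theorem \ref{thm:stab} are of order $t$.

Suppose now that a packing $X$ has density $1-\lambda$, in the sense that
$\#(X\cap B_r)/|B_r|\to1-\lambda$. The mean of $\omega_s(X-z)$ over $z\in B_r$
tends to $\lambda$. Hence the mean distance of $X$ from the best crystal on a
ball of radius $s$ is at most $C(s\lambda+1/s)$. Thus $X$ is close to a single
crystal on most balls with $1\ll s\ll1/\lambda$. Repeating the gap above with
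$t=1/2$, at intervals of length $1/\lambda$, shows that the scale $1/\lambda$ is
optimal.

\section{Packings in curved spaces}

\subsection{The packing number}

Let $M$ be a smooth closed Riemannian manifold of dimension $d\in\{8,24\}$. We
denote by $N_M(\theta)$ the largest number of points of $M$ at mutual distance
at least $\theta$. For the unit sphere this is the maximal size $A(d+1,\theta)$
of a spherical code. Set $R:=r_0/\theta$, and let $M_R$ be $M$ with distances
multiplied by $R$. Then $N_M(\theta)$ is the largest cardinality of a packing in
$M_R$, and the quantity to be estimated is
\[
\mathcal D(\theta):=1-\frac{N_M(\theta)}{\vol(M_R)}
=1-\frac{N_M(\theta)}{\vol(M)}\Big(\frac\theta{r_0}\Big)^d .
\]
In this section constants may also depend on $M$, and $R$ is large.

\subsection{An overview of normal coordinates and holonomy}

We recall three standard estimates in $M_R$ (see, e.g., \cite[Chapter 6]{BK}).
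They hold uniformly for $z\in M_R$ and $r\le cR$.

\begin{itemize}
\item[(G1)] On $B_r\subset T_zM_R$, the map $\exp_z$ changes distances and
volumes by factors $1+O(r^2/R^2)$.
\item[(G2)] Let $z'=\exp_zy$ with $|y|\le r$, and let $\Pi$ be the parallel
transport from $z$ to $z'$ along this geodesic. Then, for $|x|\le r$,
\[
\exp_{z'}^{-1}(\exp_zx)=\Pi(x-y)+O(r^3/R^2).
\]
\item[(G3)] Let $e_1,e_2\in T_zM_R$ be orthonormal. The holonomy $H$ of the
geodesic triangle with vertices $z$, $\exp_z(re_1)$, $\exp_z(re_2)$ satisfies
\[
|H-I|=\tfrac12r^2\,|\Rm_z(e_1,e_2)|+O(r^3/R^3).
\]
Here $\Rm$ is the curvature tensor of $M_R$, which scales like $R^{-2}$.
\end{itemize}

\subsection{Expansion of the packing number}

We first cut the manifold into grains of the critical size.

\begin{proposition}\label{prop:grains}
We have $\mathcal D(\theta)\le C\theta^{2/3}$.
\end{proposition}

\begin{proof}
Let $\ell:=R^{2/3}$, and let $\{z_i\}$ be a maximal $\ell$-separated subset of
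$M_R$. It has at most $C\vol(M_R)/\ell^d$ points. The sets
\[
V_i:=\{x:\dist(x,z_j)\ge\dist(x,z_i)+r_0\ \text{ for all }j\ne i\}
\]
satisfy $V_i\subset B(z_i,\ell)$, and they are at mutual distance at least
$r_0$.

Let $x$ lie in none of them, and let $z_i$ be its nearest centre. Then
$|\dist(x,z_j)-\dist(x,z_i)|<r_0$ for some $j$ with
$\ell\le\dist(z_i,z_j)\le3\ell$. In normal coordinates at $z_i$ these distances
are Euclidean up to $O(\ell^3/R^2)=O(1)$, so $x$ lies in a slab of bounded
width. For each $i$ there are boundedly many such $j$. Hence the sets $V_i$ miss
a volume of at most $C\vol(M_R)/\ell$.

In each $V_i$ we place the points of $\exp_{z_i}((1+C\ell^2/R^2)L_i)$ coming
from $B_\ell$, where $L_i$ is a crystal. By (G1) the result is a packing.
Averaging over translations, we can choose $L_i$ so that $V_i$ receives at least
$(1-C\ell^2/R^2)\vol(V_i)$ points. Thus
$\mathcal D(\theta)\le C(1/\ell+\ell^2/R^2)=2CR^{-2/3}$.
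\end{proof}

For the opposite bound, let $X$ be any packing in $M_R$, and let
$R^{1/2}\le w\le R^{2/3}$. By (G1), for a suitable $C$ the set
\[
X_z:=(1+Cw^2/R^2)\exp_z^{-1}\big(X\cap B(z,30w)\big)
\]
is a packing in $T_zM_R$. Put $\Omega(z):=\omega_w(X_z)+C_0w^{-2}$. This is a
continuous function, and by Theorem \ref{thm:stab} it is nonnegative. The same
theorem provides crystals $L_z\subset T_zM_R$ with
\begin{equation}\label{Lz}
\fint_{B_w}\delta_x(X_z,L_z)\,dx\le Cw\,\Omega(z).
\end{equation}
Each point of $X$ contributes a radial function of $z$ to $\omega_w(X_z)$.
Integrating it by means of (G1), and using $\#X\le C\vol(M_R)$ and
$w^{-2}\le w^2/R^2$, we find
\begin{equation}\label{mean}
\fint_{M_R}\Omega=1-\frac{\#X}{\vol(M_R)}+O\Big(\frac{w^2}{R^2}\Big).
\end{equation}
The next proposition shows that the left hand side exceeds the error term by an
arbitrarily large factor.

\begin{proposition}\label{prop:loop}
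Assume that $M$ is not flat. There is $c_2>0$ with the following property. For
every large integer $n$ there is $\alpha\in(0,1)$ such that, for
$w:=\alpha R^{2/3}$, all large $R$, and all packings $X$ in $M_R$,
\[
\fint_{M_R}\Omega\ge c_2\,n\,\frac{w^2}{R^2}.
\]
\end{proposition}

\begin{proof}
In this proof $c$ and $C$ are independent of $n$ and $\alpha$.

We first compare the crystals at two points $z$ and $z'=\exp_zy$, with
$|y|\le w/2$. Let $\iota(x):=\Pi(x-y)$. By (G2), the functions $h_{X_z}$ and
$h_{X_{z'}}\circ\iota$ differ by at most $Cw^3/R^2$ on $B_w$. Since
$\iota(B_{w/2})\subset B_w$, estimate \eqref{Lz} and Lemma \ref{lem:amp} iii)
give
\begin{equation}\label{step}
\dist_{B_{w/2}}\big(L_z,\iota^{-1}L_{z'}\big)\le
Cw\Big(\Omega(z)+\Omega(z')+\frac{w^2}{R^2}\Big).
\end{equation}
Let $\Lambda_z:=L_z-L_z$ be the lattice of translations of $L_z$. If the right
hand side of \eqref{step} is less than one, there is an orthogonal map $O$ of
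$T_zM_R$ such that
\begin{equation}\label{rot}
\Pi O\Lambda_z=\Lambda_{z'},\qquad
|O-I|\le C\Big(\Omega(z)+\Omega(z')+\frac{w^2}{R^2}\Big).
\end{equation}

Since $M$ is not flat, there are a coordinate ball $U\subset M$ and orthonormal
fields $e_1,e_2$, smooth near $\overline U$, such that $\Rm(e_1,e_2)$ does not
vanish on $\overline U$. For $z\in U$, regarded as a point of $M_R$, consider
the triangle in (G3) with $r=nw/4$. For large $R$ its holonomy satisfies
\begin{equation}\label{hol}
c\,n^2w^2/R^2\le|H-I|\le C\,n^2w^2/R^2 .
\end{equation}
Divide each side into $n$ equal parts. This gives points
$z=z_0,z_1,\dots,z_{3n}=z$, with consecutive distances at most $w/2$. Put
$\Sigma(z):=\sum_{j<3n}\Omega(z_j)$. We claim that
\begin{equation}\label{loop}
\Sigma(z)\ge c\,n^2w^2/R^2 .
\end{equation}

We may assume that $\Sigma(z)\le n^2w^2/R^2$. For consecutive points the right
hand side of \eqref{step} is then at most $Cn^2\alpha^3$, which is less than one
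if $\alpha$ is small. Composing the maps $\Pi O$ of \eqref{rot} around the
triangle, we obtain $S\in\Aut(\Lambda_z)$ with
\[
|S-H|\le C\big(\Sigma(z)+n\,w^2/R^2\big).
\]
Both $|S-H|$ and $|H-I|$ tend to zero as $R\to\infty$. Since $\Aut(\Lambda)$ is
finite, $S=I$ for large $R$. By \eqref{hol},
\[
c\,n^2w^2/R^2\le C\big(\Sigma(z)+n\,w^2/R^2\big),
\]
which gives \eqref{loop} when $n$ is large.

Finally, as maps from $\overline U$ to $M$, the maps $z\mapsto z_j$ converge in
$C^1$ to the inclusion as $R\to\infty$. So for large $R$ they are injective,
with Jacobian at least $1/2$. Integrating \eqref{loop} over $U$ and using
$\Omega\ge0$, we get
\[
6n\fint_{M_R}\Omega\ge c\,n^2\,\frac{w^2}{R^2}\,\frac{\vol(U)}{\vol(M)}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $M$ be a closed Riemannian manifold of dimension $d\in\{8,24\}$ that is not
flat. There are $c,C>0$ such that, for all sufficiently small $\theta$,
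\[
c\,\theta^{2/3}\le1-\frac{N_M(\theta)}{\vol(M)}\Big(\frac\theta{r_0}\Big)^d
\le C\,\theta^{2/3}.
\]
\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{prop:grains}. For the lower bound, apply
\eqref{mean} and Proposition \ref{prop:loop} to a packing of maximal
cardinality. They give
\[
\mathcal D(\theta)\ge(c_2n-C)\,\frac{w^2}{R^2}=(c_2n-C)\,\alpha^2R^{-2/3},
\]
with $C$ independent of $n$. It suffices to fix $n$ large.
\end{proof}

\begin{corollary}\label{cor:codes}
For $d\in\{8,24\}$, as $\theta\to0$,
\[
A(d+1,\theta)=\vol(S^d)\Big(\frac{r_0}\theta\Big)^d
\big(1-\Theta(\theta^{2/3})\big),
\]
where $\Theta(x)$ denotes a quantity between $cx$ and $Cx$. The largest minimal
angle $\theta_N$ of $N$ points on $S^d$ satisfies, as $N\to\infty$,
\[
\theta_N=r_0\Big(\frac{\vol(S^d)}N\Big)^{1/d}
\big(1-\Theta(N^{-2/(3d)})\big).
\]
\end{corollary}

\begin{proof}
The first formula is Theorem \ref{thm:main} for $M=S^d$. The second follows from
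it, because $A(d+1,\theta)<N\le A(d+1,\theta_N)$ for all $\theta>\theta_N$.
\end{proof}

\begin{remark}\label{rem:str}
{\rm If $M$ is flat, the construction in Proposition \ref{prop:grains} needs no
dilation and works with $\ell=cR$, so that $\mathcal D(\theta)\le C\theta$. Thus
the lower bound in Theorem \ref{thm:main} holds exactly when $M$ is not flat.
Moreover, if $X$ is optimal, then by \eqref{mean} and Proposition
\ref{prop:grains} the mean over $z$ of the right hand side of \eqref{Lz} is at
most $CwR^{-2/3}$. So, on most balls of radius $w$ with
$R^{1/2}\le w\ll R^{2/3}$, an optimal code is close to a single crystal.}
\end{remark}

\section{Conclusions and perspectives}

\subsection{Main achievements}

In flat space we have bounded the distance of an arbitrary packing from the
$E_8$ or Leech lattice in terms of its density, with the optimal rate and on the
optimal length scale. In particular, losing the lattice registry across a ball
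of radius $s$ wastes a volume of order at least $s^{d-1}$, however the defects
are arranged.

In curved spaces this estimate identifies the sign and the order of the second
term of the packing number. It also shows that optimal codes on $S^8$ and
$S^{24}$ are close to crystals on most caps of angular radius small compared
with $\theta^{1/3}$.

\subsection{Perspectives}

We have not proved that $\theta^{-2/3}\mathcal D(\theta)$ converges. Our
constants are not explicit, since several steps use compactness. Identifying a
limit would presumably require a variational problem for the shape of the grains
and the cost of their interfaces.

The proof of Theorem \ref{thm:rig} does not use the functions in (F3), and we
expect it to extend to other lattices with enough minimal vectors. Dimension
three needs a further idea: there the optimal packings are not unique, and twin
boundaries cost nothing.

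\subsection{Conclusions}

The competition between bulk misfit and surface defects, studied in \cite{FPP}
for two mismatched crystals, also governs packings in curved spaces of dimension
$8$ and $24$. There the misfit is supplied by the curvature and the critical
size is $R^{2/3}$. No arrangement improves on grains of that size by more than a
constant factor in the wasted volume.

\end{document}
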